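\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ten}{\otimes}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\sign}{sign}

\title[Surgery over $C^*$-algebras]{Surgery over $C^*$-algebras, zero in the spectrum and higher $\rho$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a surgery theorem for Hodge Laplacians twisted by flat $C^*$-vector bundles. In odd dimensions $\ge7$, over a reference space with a gap in the middle degree, the signature class is the only obstruction to opening a spectral gap. We deduce that rational injectivity of the reduced assembly map for all groups is \emph{equivalent} to the zero-in-the-spectrum property for coverings of rationally essential manifolds. In view of the recent counterexample to injectivity, this property fails in every dimension $\ge7$. Higher signatures also fail to be cut-and-paste invariant under Lott's gap condition. Finally, for the maximal as well as the reduced group $C^*$-algebra, the higher signatures and the $\rho$-classes of manifolds with a gap span exactly the kernel and the cokernel of rational assembly.
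\end{abstract}
\maketitle

\section*{Introduction}

Let $N$ be a closed oriented manifold and $\tilde N$ a Galois covering with deck transformation group $\Gamma$. The de Rham complex of $N$, twisted by the Mishchenko--Fomenko bundle, is a complex of Hilbert modules over a group $C^*$-algebra. Secondary index theory for the signature operator begins with an assumption on this complex, due to Lott \cite{lo1}: in the middle degrees it should have a spectral gap near zero. The assumption leads to higher $\rho$-invariants and to signature classes for manifolds with boundary \cite{llp}. Wahl's Atiyah--Patodi--Singer theorem \cite{wa} makes this theory available over arbitrary $C^*$-algebras, in particular over the maximal group $C^*$-algebra.

The gap is to the signature operator what positive scalar curvature is to the spin Dirac operator: it forces the index class to vanish. To draw topological conclusions one has so far needed hypotheses on the assembly map. If assembly is rationally injective, then a manifold with a gap has vanishing higher signatures, and higher signatures are invariant under cutting and pasting along such a manifold \cite{llp,llk}. In particular zero lies in the spectrum of the Hodge Laplacian of $\tilde N$ whenever $N$ is rationally essential \cite{lo2}. If $\Gamma$ is torsion-free and maximal assembly is bijective, then the $\rho$-invariants vanish \cite[\S12.2]{wa}.

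Reduced assembly is now known not to be rationally injective in general \cite{oa}. Nevertheless the vanishing of higher $\hat A$-genera under positive scalar curvature holds for all groups \cite{mw}. This raises two questions. Can the hypotheses on the group be removed for the signature operator as well? And is the index the only obstruction to a gap, as it is for positive scalar curvature on simply connected spin manifolds \cite{st}?

Our main result, Theorem \ref{main}, answers the second question positively up to bordism. It applies in odd dimensions, over any $C^*$-algebra generated by the holonomy, provided that the reference space has a gap in the middle degree. As a consequence the answer to the first question is negative in a strong sense: the hypotheses on assembly are not only sufficient, but necessary.

We describe the consequences in more detail. In Theorem \ref{bordism} we determine, for groups with enough $L^2$-acyclicity, which odd-dimensional bordism classes contain a manifold without zero in the spectrum. We also show that a relative $\rho$-invariant is a complete invariant for acyclic bordism in even dimensions. Theorem \ref{equiv} states that the zero-in-the-spectrum property for rationally essential manifolds is equivalent to rational injectivity of reduced assembly for all finitely generated groups. With \cite{oa} we obtain, in every dimension $\ge7$, a \emph{rationally essential closed manifold whose covering has no zero in the spectrum} (Theorem \ref{counter}). The closest earlier results are those of Farber--Weinberger \cite{fw} and Higson--Roe--Schick \cite{hrs}. Their manifolds without zero in the spectrum are boundaries of thickenings, so all their higher signatures vanish. The failure of cut-and-paste invariance is derived in \S\ref{cutpaste}.

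In \S\ref{rho} we fix the group and allow the maximal completion. We identify the span of the higher signatures of manifolds with a gap with the kernel of assembly (Theorem \ref{kernel}), and the span of their $\rho$-classes with the cokernel (Theorem \ref{cokernel}). For torsion-free groups this turns the rational Baum--Connes conjecture into a statement about closed manifolds. The $\rho$-classes are the $C^*$-algebraic version of Weinberger's $L$-theoretic invariants \cite{wb}.

The proof uses Wall's Heegaard splittings \cite{wall} in the setting of Kreck's modified surgery \cite{kr}. Its model is the theorem of Cappell--Shaneson \cite{cs} that odd-dimensional homology surgery obstructions inject into the $L$-groups of the coefficient ring. That theorem needs coefficients that can be lifted to the integral group ring, which fails for a $C^*$-algebra. The new observation is that approximation can replace lifting. The Lagrangians complementary to a given one form a linear space, and the property we need of such a Lagrangian is open. A rational approximation therefore suffices, and it can be realized by embedded spheres in the Heegaard surface.

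We point out the limits of these results. We do not decide the zero-in-the-spectrum conjecture for closed \emph{aspherical} manifolds, nor the strong Novikov conjecture for the maximal algebra. The surgery theorem is proven in odd dimensions only. Theorem \ref{counter} and Corollary \ref{cp} depend on the preprint \cite{oa}; nothing else does. The group of \cite{oa} is asserted to be finitely generated. Our covering can be taken universal whenever the input group is finitely presented.

\subsection*{Conventions}

Manifolds are smooth, compact and oriented. Throughout,
$$n=2k+1\ge7,\qquad \ve=(-1)^k .$$
By $\A$ we denote a unital \emph{real} $C^*$-algebra and by $\A_\C$ its complexification. Accordingly $C^*\Gamma$ and $C^*_r\Gamma$ are the real group $C^*$-algebras. Complexes are nonnegatively graded and consist of finitely generated projective right $\A$-modules. The letter $V$ stands for an arbitrary left $\A$-module.

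The group $\Gamma$ is finitely generated. A \emph{$\Gamma$-manifold} is a closed connected manifold $N$ with a surjection $\pi_1N\to\Gamma$. We write $\tilde N$ for the associated covering and $f:N\to B\Gamma$ for its classifying map. We call $N$ \emph{rationally essential} if $f_*[N]\ne0$ in $H_*(\Gamma;\Q)$.

\tableofcontents

\section{Gaps and signature classes}

\subsection{Gaps}

Let $X$ be a connected CW-complex with finite skeleta and with a homomorphism from $\pi_1X$ to the unitary group of $\A$. We write $C(X)$ for the cellular chain complex with coefficients in $\A$, and $H_j(X;V)$ for the homology of $C(X)\ten_\A V$. Spaces mapping to $X$ carry the induced coefficients.

\begin{lem}\label{gap}
For a complex $C$ and an integer $j$ the following are equivalent.
\begin{enumerate}
\item $H_j(C\ten_\A V)=0$ for all $V$.
\item $C$ is chain equivalent to a complex that is zero in degree $j$.
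\item The Laplacian $\Delta_j=\partial\partial^*+\partial^*\partial$ on the Hilbert module $C_j$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly (2) implies (1). Assume (1) and set $Q=\Coker\partial_{j+1}$. Then $Q\ten V\to C_{j-1}\ten V$ is injective for all $V$. A pure monomorphism with finitely presented cokernel splits. So $Q$ is a direct summand of $C_{j-1}$ and is projective. It follows that $C_j\to Q$ and $C_{j+1}\to\operatorname{Im}\partial_{j+1}$ split too. Removing two contractible summands gives (2).

If (3) holds, then $1=\partial(\partial^*\Delta_j^{-1})+(\Delta_j^{-1}\partial^*)\partial$ on $C_j$, which implies (1). If (3) fails, the GNS construction gives a Hilbert space representation $V$ of $\A_\C$ in which $\Delta_j$ has a nonzero kernel. A vector in the kernel is a cycle orthogonal to the boundaries, so (1) fails.
\end{proof}

\begin{ddd}
In this situation we say that $C$ has a {\rm gap} in degree $j$. A space $X$ is {\rm acyclic} if $C(X)$ has a gap in all degrees. A closed manifold of dimension $2l+1$ is {\rm gapped} if it has gaps in the degrees $l$ and $l+1$.
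\end{ddd}

By (2), gaps pass to dual complexes. Hence by Poincar\'e duality one of the two gaps of a gapped manifold implies the other. A closed manifold has a gap in degree $j$ if and only if the twisted Hodge Laplacian on $j$-forms is invertible, see \cite{llp}. In particular a $\Gamma$-manifold is acyclic over $C_r^*\Gamma$ if and only if zero is not in the spectrum of the Hodge Laplacian on the $L^2$-forms of $\tilde N$, see \cite{hrs}, \cite[Ch.~12]{lu}.

\subsection{Poincar\'e complexes}\label{poinc}

Let $L_m(\A)$ be the cobordism group of $m$-dimensional symmetric Poincar\'e complexes of stably free $\A$-modules. Since $\frac12\in\A$, it agrees with the quadratic $L$-group. We use the following facts from \cite{ra1} and \cite[\S\S1.6--1.7]{ra2}.

\begin{enumerate}
\item[(L1)] A manifold $N$ of dimension $m$ with empty or acyclic boundary has a signature $\sigma(N)=[C(N)]\in L_m(\A)$. It is invariant under bordism relative to the boundary, additive, and compatible with products.

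\item[(L2)] Two null-cobordisms $D_1,D_2$ of a Poincar\'e complex can be glued to a Poincar\'e complex $D_1\cup D_2$, the orientation of $D_2$ being reversed. It holds that $[D_1\cup D_2]+[D_2\cup D_3]=[D_1\cup D_3]$.

\item[(L3)] A nonsingular $\ve$-hermitian form $H$, placed in degree $k$, is a $2k$-dimensional Poincar\'e complex. A Lagrangian $F\subset H$, that is, a direct summand with $F=F^\perp$, gives a null-cobordism $H\to H/F$. Two stably free Lagrangians $F,G$ thus define the class $[F,G]\in L_n(\A)$ of the formation $(H;F,G)$.

Let $H(M)=M\oplus M^*$ be the hyperbolic form and let $\mathcal T=(H(\A);\A,\A^*)$ be the trivial formation. Then $[F,G]=0$ if and only if there are $s,s'\ge0$ and a possibly singular $(-\ve)$-hermitian form $\beta:M\to M^*$ with
$$(H;F,G)\oplus\mathcal T^s\cong(H(M);M,\operatorname{graph}\beta)\oplus\mathcal T^{s'} .$$
\end{enumerate}

Our reference spaces will be of the following kind.

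\begin{ddd}\label{adm}
Let $B$ be a connected CW-complex with finite skeleta and with a homomorphism from $\pi_1B$ to the unitary group of $\A$. We call $B$ {\rm admissible} if
\begin{enumerate}
\item the image of $\pi_1B$ spans a dense subspace of $\A$, and
\item $C(B)$ is chain equivalent to a complex of free modules that is zero in degree $k$.
\end{enumerate}
\end{ddd}

\begin{lem}\label{trunc}
Let $E$ be an $n$-dimensional Poincar\'e complex with a gap in degree $k$.
\begin{enumerate}
\item There is an equivalence $E\simeq D\oplus D^{n-*}$ with $D$ concentrated in degrees $<k$, and the projection $E\to D$ is a null-cobordism.
\item Assume that $B$ is admissible and that there are chain maps $E\leftarrow C\to C(B)$ inducing isomorphisms on homology in degrees $<k$. Then $D$ can be chosen free. In particular $E$ is equivalent to a free complex and $[E]=0\in L_n(\A)$.
\end{enumerate}
\end{lem}

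\begin{proof}
(1) By Lemma \ref{gap} we may assume that $E=D\oplus D'$, with $D$ in degrees $<k$ and $D'$ in degrees $>k$. For degree reasons the duality map is a sum of equivalences $D^{n-*}\to D'$ and $D'^{n-*}\to D$. Since $D\ten_\A D$ vanishes in degrees $\ge n$, the projection $E\to D$ with the zero structure on $D$ is a symmetric pair. It is Poincar\'e because $D^{n-*}\to D'$ is an equivalence.

(2) Write $C(B)\simeq D_B\oplus D_B'$ in the same way, with $D_B$ free. The mapping cone of $C\to E\to D$ has no homology in degrees $\le k$. Since $D$ is projective of dimension $<k$, the map $C\to D$ has a homotopy section. The composition $D\to C\to D_B$ is a homology isomorphism, hence a chain equivalence.
\end{proof}

\subsection{Comparison with $K$-theory}\label{compK}

There is a natural injection
$$L_m(\A)\ten\Q\to K_m(\A_\C)\ten\Q ,$$
and rationally it makes no difference whether one uses stably free or projective modules \cite{ro,ln}. For $m$ even the injection sends an invertible hermitian matrix $b$ to the class $\sign(b)$, the difference of its positive and negative spectral projections. For a skew-hermitian $b$ one uses $ib$ instead. For closed $N$ it sends $\sigma(N)$ to a nonzero multiple of the index class of the twisted signature operator \cite{km,hr}.

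Now let $\A=C^*\Gamma$ or $\A=C_r^*\Gamma$. The rational assembly map is
$$\mu_m:K_m(B\Gamma)\ten\Q=\bigoplus_{d\equiv m\ (2)}H_d(\Gamma;\Q)\to K_m(\A_\C)\ten\Q .$$
For a closed manifold $f:N\to B\Gamma$ of dimension $m$, let $s(N)\in K_m(B\Gamma)\ten\Q$ be the class of the signature operator. Its component of degree $m-4j$ is a nonzero multiple of $f_*(L_j(N)\cap[N])$. Hence $s(N)=0$ means that all higher signatures vanish. The index class is $\mu_m(s(N))$, so
\begin{equation}\label{torsion}
\sigma(N)\ \text{is torsion}\iff\mu_m(s(N))=0 .
\end{equation}
Assembly commutes with complex conjugation. Therefore $\Ker\mu_m$ is spanned by classes whose components have degrees in a single residue class modulo $4$.

\begin{lem}\label{repr}
Let $K\to B\Gamma$ be a finite complex and let $z$ be in the image of $\bigoplus_{j\ge0}H_{m-4j}(K;\Q)$. Then a nonzero multiple of $z$ equals $s(N)$, where $N\to K$ is a disjoint union of $m$-dimensional products $Z\times P$. Here $Z\to K$ is stably framed, $\dim Z\le\dim K$, and $P$ is a point or an almost parallelizable manifold.
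\end{lem}

\begin{proof}
By Serre's theorem every rational homology class has a nonzero multiple represented by a stably framed manifold $Z$. In every dimension $4j>0$ there is an almost parallelizable $P$ with nonzero signature \cite{mk}. Then $s(Z\times P)$ is a nonzero multiple of the image of $[Z]$. Take an integral linear combination.
\end{proof}

\section{Heegaard splittings}\label{heeg}

Let $B$ be admissible, $\pi=\pi_1B$, and let $\xi$ be an oriented stable vector bundle on $B$. A \emph{$B$-manifold} is a manifold $N$ with a map $N\to B$ and an identification of its stable normal bundle with the pullback of $\xi$.

In this section $N$ is an $n$-dimensional $B$-manifold with empty or acyclic boundary, and $N\to B$ is $k$-connected. All constructions take place in the interior of $N$.

The $\Z\pi$-module $\pi_{k+1}(B,N)$ is finitely generated. We represent generators by disjoint tubes $S^k\times D^{k+1}\subset N$, framed so that surgery on them is compatible with the $B$-structure \cite[Lemma 2]{kr}. Further tubes with this compatibility may be added. Let $r$ be the number of tubes. Let $T\subset N$ be a regular neighbourhood of a wedge of circles generating $\pi$, disjoint from the tubes. Joining the tubes to $T$ along arcs we get
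$$U=T\,\natural\,r(S^k\times D^{k+1}),\qquad \Sigma=\partial U=\partial T\,\#\,r(S^k\times S^k),\qquad W=\overline{N\setminus U} .$$
By the choice of the framings, the $B$-structure on $U$ is induced from $T$ by a degree one normal map $(U,\Sigma)\to(T,\partial T)$.

The group $\Phi=\pi_1\Sigma=\pi_1\partial T$ is free and surjects onto $\pi$. The surgery kernel of $\Sigma\to\partial T$ is the hyperbolic $\ve$-quadratic form over $\Z\Phi$ whose basis consists of the longitudes $e_i$ and the meridians $f_i$. Let $H\cong\A^{2r}$ be the induced form over $\A$, and let $F\subset H$ be the Lagrangian spanned by the $f_i$. The manifold $\partial T$ has cells only in the dimensions $0,1,2k-1,2k$, and $k\ge3$. Hence
\begin{equation}\label{sigma}
H_{k-1}(\Sigma;V)=0,\qquad H_k(\Sigma;V)=H\ten V,\qquad H_k(U;V)=(H/F)\ten V .
\end{equation}

\begin{prop}\label{lagr}
There is a Lagrangian $G\subset H$ such that for all $V$ the inclusion $\Sigma\subset W$ induces an isomorphism $(H/G)\ten V\cong H_k(W;V)$.
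\end{prop}

\begin{proof}
By the Hurewicz theorem $H_{k+1}(B,N;V)=\pi_{k+1}(B,N)\ten_{\Z\pi}V$. Since $H_k(B;V)=0$, the map $H_k(U;V)\to H_k(N;V)$ is onto. Also $H_{k-1}(U;V)=0$. Thus
$$H_k(W,\Sigma;V)=H_k(N,U;V)=0 .$$
Since $\partial N$ is acyclic, duality shows that $W$ has a gap in degree $k+1$.

Set $G=H_{k+1}(W,\Sigma;\A)$. By Lemma \ref{gap} we may take $C(W,\Sigma)$ to be zero in degree $k$. So $G$ is finitely presented, and
$$H_{k+1}(W,\Sigma;V)=G\ten V,\qquad H^{k+1}(W,\Sigma;\A)=G^* .$$
The sequence of the pair now reads
$$0\to G\ten V\to H\ten V\to H_k(W;V)\to0 .$$
Hence $G$ is a pure submodule of $H$ with finitely presented quotient, and thus a direct summand. Poincar\'e duality identifies the exact sequence $G\to H\to H_k(W;\A)$ with
$$H^k(W;\A)\to H^*\to G^* ,$$
where the second map is restriction. This says that $G=G^\perp$.
\end{proof}

\begin{prop}\label{class}
The module $G$ is stably free, and $\sigma(N)=[G,F]\in L_n(\A)$.
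\end{prop}

\begin{proof}
As a Poincar\'e complex, $C(\Sigma)$ is the sum of $C(\partial T)$ and $H$. For a Lagrangian $L\subset H$ let $U_L$ be the sum of the null-cobordisms $C(\partial T)\to C(T)$ and $H\to H/L$. The degree one map $U\to T$ splits $C(U)$ in this way, so that $C(U)\simeq U_F$ as null-cobordisms.

Since $\frac12\in\A$, we can choose $L$ complementary to $G$. Set $E=C(W)\cup U_L$. The map $H\to H/G\oplus H/L$ is an isomorphism. By \eqref{sigma}, Prop.~\ref{lagr} and the Mayer--Vietoris sequence, $E$ has a gap in degree $k$.

The cones of $C(W)\to E$ and of $C(W)\to C(N)$ are concentrated in degrees $>k$, up to equivalence. So Lemma \ref{trunc}(2) applies with $C=C(W)$. In particular the Euler class of $E$ in $\tilde K_0(\A)$ vanishes. This class equals $\pm[H/L]$, because $C(W)$, $C(\Sigma)$ and $C(T)$ are free. Hence $G\cong H/L$ and $L\cong G^*$ are stably free.

Furthermore $[E]=0$ by the same lemma, and the double of $T$ bounds. By (L2)
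$$\sigma(N)=[C(W)\cup U_F]=[E]+[U_L\cup U_F]=[L,F] .$$
Finally $[G,L]=0$, since the complex glued from two complementary Lagrangians is contractible. Thus $[L,F]=[G,F]$.
\end{proof}

\section{The surgery theorem}

\subsection{A rational complement}

We keep the notation of \S\ref{heeg}.

\begin{lem}\label{compl}
Assume that $\sigma(N)=0$. After adding trivial tubes to $U$, there are an integer $q>0$ and a matrix $c\in M_r(\Z\Phi)$ such that the elements
$$x_i=e_i\,q+\sum_jf_j\,(c-\ve c^*)_{ji},\qquad i=1,\dots,r,$$
form a basis of a Lagrangian $X\subset H$ complementary to both $F$ and $G$.
\end{lem}

\begin{proof}
For an unknotted tube in a small ball, the longitude bounds in the complement. So adding such a tube adds $\mathcal T$ to the formation $(H;F,G)$. By Prop.~\ref{class} and (L3) we can therefore arrange that
$$(H;F,G)\cong(H(M);M,\operatorname{graph}\beta)\oplus\mathcal T^{s'}$$
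with $s'$ even. In the first summand, $M^*$ is a Lagrangian complementary to both given ones. In the second summand, the graph of a nonsingular $(-\ve)$-hermitian form on $\A^{s'}$ has this property. Such a form exists because $s'$ is even. Hence $F$ and $G$ have a common Lagrangian complement.

The Lagrangians complementary to $F$ are exactly the spans
$$X_b=\Bigl\langle e_i+\sum_jf_jb_{ji}\ :\ i=1,\dots,r\Bigr\rangle,\qquad b\in M_r(\A),\quad b^*=-\ve b .$$
The Lagrangian $X_b$ is complementary to $G$ if and only if the map $\A^r\to H/G$ given by this basis is invertible. This is an open condition on $b$, and we have just seen that some $b$ satisfies it.

By admissibility the image of $\Q\Phi$ is dense in $\A$. Choose $c$ and $q$ with $c/q$ close to $b/2$. Then $b'=(c-\ve c^*)/q$ is $(-\ve)$-hermitian and close to $b$. Take $X=X_{b'}$.
\end{proof}

\subsection{The theorem}

\begin{theorem}\label{main}
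Let $n=2k+1\ge7$ and let $B$ be admissible. Let $N$ be an $n$-dimensional $B$-manifold with empty or acyclic boundary. The following are equivalent.
\begin{enumerate}
\item $\sigma(N)=0$ in $L_n(\A)$.
\item $N$ is $B$-bordant, relative to the boundary, to a manifold $N'$ such that $N'\to B$ is $k$-connected and $N'$ has gaps in the degrees $k$ and $k+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
That (2) implies (1) is Lemma \ref{trunc}(2) with $C=E=C(N')$.

Assume (1). By surgery below the middle dimension we make $N\to B$ $k$-connected \cite[Cor.~1]{kr}. Choose a splitting $N=W\cup_\Sigma U$ and elements $x_i$ as in Lemma \ref{compl}. We regard the $x_i$ as elements of the surgery kernel of $\Sigma\to\partial T$ over $\Z\Phi$.

Set $a=c-\ve c^*$. The intersection number of $x_i$ and $x_l$ is $q(a_{il}+\ve a_{li}^*)=0$. The self-intersection of $x_i$ is the class of $q(c_{ii}-\ve c_{ii}^*)$ in $\Z\Phi/\{y-\ve y^*\}$, which is zero. Since $\dim\Sigma=2k\ge6$, the $x_i$ are represented by disjoint framed embedded spheres on which one can perform surgery on the normal map \cite[Theorems 1.1 and 5.2]{wall}. This does not require the $x_i$ to span a direct summand over $\Z\Phi$.

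Let $Y$ be the trace of these surgeries. It is a $B$-bordism from $\Sigma$ to a manifold $\Sigma'$. Define
$$N'=(W\cup_\Sigma Y)\cup_{\Sigma'}(-Y\cup_\Sigma U) .$$
This is the result of surgery on the same $k$-spheres, viewed in $N$. In particular $N'$ is $B$-bordant to $N$. The trace arises from either end by attaching handles of index $k+1$. Hence $N'\to B$ is again $k$-connected.

Up to homotopy, $Y$ is obtained from $\Sigma$ by attaching $(k+1)$-cells along the $x_i$. By \eqref{sigma}, Prop.~\ref{lagr} and Lemma \ref{compl},
\begin{align*}
H_k(W\cup Y;V)&=\bigl(H/(G+X)\bigr)\ten V=0,\\
H_k(Y\cup U;V)&=\bigl(H/(F+X)\bigr)\ten V=0 .
\end{align*}
In the same way $H_k(Y;V)=(H/X)\ten V$ and $H_{k-1}(Y;V)=0$.

The map $H_k(Y;V)\to H_k(Y,\Sigma';V)=V^r$ is given by intersection with the $x_i$. It is onto, because the $x_i$ are a basis of a direct summand of the nonsingular form $H$. The sequence of the pair $(Y,\Sigma')$ now gives $H_{k-1}(\Sigma';V)=0$. By the Mayer--Vietoris sequence $H_k(N';V)=0$ for all $V$. The gap in degree $k+1$ follows by duality.
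\end{proof}

In even dimensions the corresponding argument would have to approximate a Lagrangian of a given intersection form by an exactly isotropic rational submodule. We have no substitute for Lemma \ref{compl} in that case.

\section{Application: zero in the spectrum}

In this section $\A=C_r^*\Gamma$. Thus a $\Gamma$-manifold is acyclic if and only if zero is not in the spectrum of $\tilde N$.

\subsection{Acyclic manifolds up to bordism}

Let $K$ be a finite connected complex with a surjection $\pi_1K\to\Gamma$, and assume that
\begin{equation}\label{low}
H_j(K;\A)=0\qquad\text{for }j\le k .
\end{equation}
Let $M_0,M_1\to K$ be closed acyclic manifolds of dimension $2k$, and let $N\to K$ be a bordism between them. By additivity the class
$$\rho(M_0,M_1)=[\sigma(N)]\in L_n(\A)/\sigma(\Omega_n^{SO}(K))$$
does not depend on $N$.

\begin{theorem}\label{bordism}
Assume \eqref{low}.
\begin{enumerate}
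\item A class $[N]\in\Omega^{SO}_n(K)$ contains an acyclic manifold if and only if $\sigma(N)=0$. Some nonzero multiple of the class contains one if and only if $\mu_1(s(N))=0$. The acyclic manifold can be chosen with fundamental group $\pi_1K$.
\item There is an acyclic bordism over $K$ between $M_0$ and $M_1$ if and only if $\rho(M_0,M_1)=0$.
\end{enumerate}
The same holds for stably framed bordism.
\end{theorem}

\begin{proof}
By \eqref{low} the complex $C(K)$ splits in degrees $\le k$. It is therefore equivalent to a free complex concentrated in degrees $>k$. The same is then true for $B=K\times BSO$. In the framed case take $B=K$. In both cases $B$ is admissible.

The manifold $N'$ of Theorem \ref{main} has gaps in degrees $<k$, because $N'\to B$ is $k$-connected. It has gaps in degrees $k$ and $k+1$ by the theorem, and in the remaining degrees by duality. So it is acyclic. Conversely, an acyclic manifold has vanishing signature. Together with \eqref{torsion} this proves (1).

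For (2), add a closed manifold to the bordism $N$ in order to achieve $\sigma(N)=0$, and argue in the same way.
\end{proof}

\subsection{Essential manifolds}

\begin{prop}\label{ess}
Let $\Lambda$ be a finitely generated group and let $M\to B\Lambda$ be a closed manifold of dimension $d$. Assume that the image of $[M]$ in $H_d(\Lambda;\Q)$ is nonzero and that $\sigma(M)\in L_d(C_r^*\Lambda)$ is torsion. Let $n=2k+1\ge\max(d,7)$, and set
$$\Gamma=\Lambda\times\Z^{n-d}\times(\mathbb F_2)^{k+1},$$
where $\mathbb F_2$ is the free group of rank two. Then there is an acyclic, rationally essential $\Gamma$-manifold $N'$ of dimension $n$.

If $M$ is stably parallelizable, then $N'$ can be chosen stably parallelizable. If $\Lambda$ is finitely presented, we can achieve $\pi_1N'=\Gamma$.
\end{prop}

\begin{proof}
Factor $M\to B\Lambda$ through a finite connected complex $K_0$ such that $\pi_1K_0\to\Lambda$ is onto. If $\Lambda$ is finitely presented, we arrange that this map is bijective. Set
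$$K=K_0\times T^{n-d}\times(S^1\vee S^1)^{k+1} .$$
Since $\mathbb F_2$ is not amenable, the Laplacian of $S^1\vee S^1$ in degree zero is invertible over $C_r^*\mathbb F_2$. So the chain complex of $S^1\vee S^1$ is equivalent to one concentrated in degree $1$. The complex $C(K)$ is induced from the tensor product of the complexes of the factors. Hence \eqref{low} holds.

Let $N=M\times T^{n-d}\times\{\mathrm{pt}\}\to K$. By the product formula $\sigma(N)$ is torsion. By the K\"unneth formula the image of $[N]$ in $H_n(\Gamma;\Q)$ is nonzero. Apply Theorem \ref{bordism}(1) to a suitable multiple of $N$. The image of the fundamental class is a bordism invariant, so the resulting manifold is rationally essential.
\end{proof}

\begin{theorem}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item For every finitely generated group $\Gamma$, the assembly map $K_*(B\Gamma)\to K_*((C_r^*\Gamma)_\C)$ is rationally injective.
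\item For every $\Gamma$ and every rationally essential $\Gamma$-manifold $N$, zero is in the spectrum of the Hodge Laplacian of $\tilde N$.
\end{enumerate}
The equivalence also holds if (1) is restricted to finitely presented groups and (2) to universal coverings.
\end{theorem}

\begin{proof}
That (1) implies (2) is well known. If $N$ is acyclic, then $\sigma(N)=0$. So $s(N)=0$ by (1) and \eqref{torsion}, and in particular $f_*[N]=0$.

Assume that (1) fails for $\Lambda$. By \S\ref{compK} the kernel contains a class $z=z_d+z_{d-4}+\dots$ with $z_d\ne0$. Lemma \ref{repr} gives a closed $d$-manifold $M\to B\Lambda$ such that $s(M)$ is a nonzero multiple of $z$. Then the image of $[M]$ is a nonzero multiple of $z_d$, and $\sigma(M)$ is torsion by \eqref{torsion}. Now Prop.~\ref{ess} contradicts (2).
\end{proof}

We quote the following result from \cite{oa}: there are a finitely generated torsion-free group $\Lambda$ and an embedding $\Z^2\to\Lambda$ such that the fundamental class of $T^2$ is nonzero in $H_2(\Lambda;\Q)$, while the Bott class of $\Z^2$ maps to zero in $K_0((C_r^*\Lambda)_\C)$.

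\begin{theorem}\label{counter}
For every $m\ge7$ there are a finitely generated torsion-free group $\Gamma$ and a stably parallelizable, rationally essential $\Gamma$-manifold $N$ of dimension $m$ such that the Hodge Laplacian on the $L^2$-forms of $\tilde N$ is invertible in all degrees.
\end{theorem}

\begin{proof}
The index class of the signature operator of $T^2$ is a multiple of the Bott class. So Prop.~\ref{ess} applies to $M=T^2\to B\Lambda$. This settles the case of odd $m$. For even $m$, take the product with $S^1$ and replace $\Gamma$ by $\Gamma\times\Z$. The product of an acyclic manifold with $S^1$ is acyclic, since its chain complex is induced from a tensor product with a contractible complex.
\end{proof}

For all sufficiently large $m$, the existence of acyclic essential manifolds needs only the failure of rational injectivity for some group, by the proof of Theorem \ref{equiv}. By \cite[Theorem 1.1]{mw}, the manifolds of Theorem \ref{counter} carry no metric of positive scalar curvature.

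\subsection{Cutting and pasting}\label{cutpaste}

Following \cite{llp,llk}, two closed manifolds over $B\Gamma$ are called cut-and-paste equivalent along a hypersurface if they are glued along it from the same two pieces, and if their reference maps are homotopic on each piece.

\begin{cor}\label{cp}
There are a finitely generated torsion-free group $\Gamma'$ and two $\Gamma'$-manifolds of dimension $8$ with the following properties. They are cut-and-paste equivalent along a hypersurface that is acyclic over $C_r^*\Gamma'$, and they have different higher signatures.
\end{cor}

\begin{proof}
Let $f:N\to B\Gamma$ be as in Theorem \ref{counter} with $m=7$, and set $\Gamma'=\Gamma\times\Z$. Equip $N\times S^1$ with the two reference maps $f_\pm(x,z)=(f(x),z^{\pm1})$. Cut along $N\times\{1,-1\}$. The covering of this hypersurface is a disjoint union of copies of $\tilde N$, so the hypersurface is acyclic. On each of the two pieces $f_+$ and $f_-$ are homotopic.

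Choose $u\in H^7(\Gamma;\Q)$ with $\langle u,f_*[N]\rangle\ne0$, and let $t$ generate $H^1(S^1)$. The two higher signatures associated to $u\times t$ are nonzero and have opposite signs.
\end{proof}

\section{Application: $\rho$-invariants}\label{rho}

Now we fix $\Gamma$, and $\A$ is either $C^*\Gamma$ or $C_r^*\Gamma$.

\subsection{Higher signatures of manifolds with a gap}

The condition used in \cite[\S12.2]{wa} for a manifold of dimension $2l+1$ is that the twisted differential from $l$-forms to $(l+1)$-forms has closed range. We call it the \emph{closed range condition}. Gapped manifolds satisfy it. It implies that the signature operator has a trivializing operator, so that its index class vanishes.

\begin{theorem}\label{kernel}
The classes $s(N)$ of odd-dimensional gapped $\Gamma$-manifolds span $\Ker\mu_1$. Hence the following are equivalent.
\begin{enumerate}
\item $\mu_1$ is injective.
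\item All higher signatures vanish for every odd-dimensional $\Gamma$-manifold satisfying the closed range condition.
\item All higher signatures vanish for every odd-dimensional gapped $\Gamma$-manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
By the preceding remarks, $s(N)\in\Ker\mu_1$ whenever the closed range condition holds.

Conversely, let $z\in\Ker\mu_1$ have components in a single residue class modulo $4$. Choose a finite connected complex $K\to B\Gamma$ carrying $z$, with $\pi_1K\to\Gamma$ onto. Choose $n=2k+1\ge7$ in the same residue class, with $k>\dim K$. Set
$$B=K\times BO\langle k+1\rangle ,$$
where the second factor is the $k$-connected cover of $BO$, with its universal bundle. This factor has a CW-model with finite skeleta and without cells of dimension $1,\dots,k$. So $B$ has no $k$-cells and is admissible.

Let $N$ be a union of products $Z\times P$ as in Lemma \ref{repr}. The stable normal bundle of $P$ is pulled back from a sphere of dimension $n-\dim Z>k$. Hence $N$ is a $B$-manifold. By \eqref{torsion}, a multiple of $N$ has vanishing signature in $L_n(\A)$. Theorem \ref{main} yields a gapped $\Gamma$-manifold $N'$ such that $s(N')$ is a nonzero multiple of $z$.
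\end{proof}

For the maximal algebra, the proof of Lemma \ref{gap} shows that a gap in degree $j$ is equivalent to the absence of harmonic $j$-cochains in all unitary representations. So rational injectivity of maximal assembly in odd degree has the following equivalent form. Every $\Gamma$-manifold of dimension $2l+1$ with a nonzero higher signature carries a nonzero harmonic $l$-cochain with values in some unitary representation of $\Gamma$.

\subsection{The range of the $\rho$-class}

Let $N$ be a gapped $\Gamma$-manifold of dimension $n$ that bounds a manifold $W$ over $B\Gamma$. Let $D$ be the null-cobordism of $C(N)$ from Lemma \ref{trunc}(1). It is determined up to equivalence by $C(N)$. The Poincar\'e complex $C(W)\cup D$ defines a class
$$\sigma(W,N)\in K_0(\A_\C)\ten\Q ,$$
where we normalize the comparison map so that a form $b$ gives $\sign(b)$. By (L2), a different choice of $W$ changes this class by the signature of a closed manifold. As in \cite{wb} we define
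$$\rho(N)=[\sigma(W,N)]\in\Coker\mu_0 .$$

\begin{prop}\label{real}
Let $K$ be a finite connected $2$-complex with a surjection $\pi_1K\to\Gamma$. Let $c\in M_r(\Z\pi_1K)$ be such that $a=c-\ve c^*$ is invertible over $\A$. Then there is a gapped $\Gamma$-manifold $N=\partial W$ of dimension $n$ with the following properties: $\pi_1N=\pi_1W=\pi_1K$, the intersection form of $W$ is $a$, and $\sigma(W,N)=\sign(a)$.
\end{prop}

\begin{proof}
Start with a regular neighbourhood of $K$ in $\R^{n+1}$. Attach $r$ handles of index $k+1$ along null-homotopic spheres in such a way that the intersection matrix is $a$. This is the construction in the proof of \cite[Theorem 5.8]{wall}, which does not use nonsingularity. We get $W\simeq K\vee\bigvee_rS^{k+1}$, and $\pi_1N=\pi_1K$. The exact sequence
$$V^r=H_{k+1}(W;V)\xrightarrow{\ a\ }H_{k+1}(W,N;V)=V^r\to H_k(N;V)\to H_k(W;V)=0$$
shows that $N$ is gapped.

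As in the proof of Lemma \ref{trunc}(2) we have $D\simeq C(K)$. Hence $C(W)\cup D$ is equivalent to a complex supported in the degrees $\le2$, in degree $k+1$, and in the degrees $\ge2k$. Since $k\ge3$, it is the orthogonal sum of the form $a$ and a complex built from the outer degrees. The latter bounds by the argument of Lemma \ref{trunc}(1).
\end{proof}

\begin{theorem}\label{cokernel}
The $\rho$-classes of null-bordant gapped $\Gamma$-manifolds of dimensions $7$ and $9$ span $\Coker\mu_0$. In particular, $\mu_0$ is surjective if and only if all these classes vanish.
\end{theorem}

\begin{proof}
Let $b$ be an invertible $(-\ve)$-hermitian matrix over $\A$. Approximate it by a matrix $(c-\ve c^*)/q$ as in the proof of Lemma \ref{compl}. Then $c-\ve c^*$ is invertible and has the same signature as $b$. So by Prop.~\ref{real} it suffices to show that the signatures of hermitian matrices ($k=3$) and skew-hermitian matrices ($k=4$) over $\A$ span $K_0(\A_\C)\ten\Q$.

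Let $p\in M_r(\A_\C)$ be a projection and set $y=2[p]-r[1]$. Regard $2p-1$ and multiplication by $i$ as commuting matrices $h,J\in M_{2r}(\A)$. Then $h$ is hermitian with signature $y+\bar y$, and $Jh$ is skew-hermitian with signature $\bar y-y$. The class $[1]$ is the signature of the unit form. Hence $[p]$ lies in the span.
\end{proof}

In each parity, the assembly map of $\Gamma\times\Z$ is the direct sum of the two assembly maps of $\Gamma$. So Theorems \ref{kernel} and \ref{cokernel} give:

\begin{cor}
The rational assembly map $K_*(B\Gamma)\ten\Q\to K_*(\A_\C)\ten\Q$ is bijective if and only if the following two statements hold for $\Gamma\times\Z$. All odd-dimensional gapped manifolds have vanishing higher signatures, and all null-bordant gapped manifolds of odd dimension $\ge7$ have vanishing $\rho$-class.
\end{cor}

{\bf Example:} Let $\Gamma$ be an infinite, finitely presented, torsion-free group with property (T), for instance a torsion-free cocompact lattice in $Sp(2,1)$. Let $\A=C^*\Gamma$. It is classical that the Kazhdan projection does not lie in the image of maximal assembly. We realize it geometrically.

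Let $\Delta=\sum_s(2-s-s^{-1})$, the sum being taken over a finite generating set. For a large integer $q$, the spectrum of $c=q\Delta-1$ in $\A$ is contained in $\{-1\}\cup[1,\infty)$. Apply Prop.~\ref{real} with $k$ odd, $\pi_1K=\Gamma$ and $a=2c$. The form $a$ is negative in the trivial representation and positive in the regular one. Thus $W$ has signature $-1$ and $L^2$-signature $+1$.

The Cheeger--Gromov invariant of $N=\partial W$ is, up to sign, the difference of these two numbers, see \cite{ls}. So it is nonzero. On the other hand, $N$ has torsion-free fundamental group and satisfies the closed range condition over $C^*\Gamma$. Hence the hypothesis on the assembly map cannot be dropped from the vanishing theorem for the $\rho$-invariants of the signature operator in \cite[\S12.2]{wa}.

\end{document}
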